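\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title{Bounded symplectic forms on negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every even-dimensional Hadamard manifold with pinched negative curvature, and in particular every real hyperbolic space $\mathbf H^{2n}$, is bi-Lipschitz to an almost K\"ahler manifold of bounded geometry.

The first part of the paper concerns contact forms. We prove that a contact structure on a closed Riemannian manifold can be isotoped so that it twists uniformly at any sufficiently small prescribed scale, with constants that depend only on the dimension.

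The second part applies this at a sequence of scales to the concentric spheres of a Hadamard manifold. The resulting contact forms fit together into a bounded $1$--form whose differential is uniformly nondegenerate.
\end{abstract}

\maketitle

\section{Introduction}

K\"ahler geometry and real hyperbolic geometry are known to be incompatible in several ways. A closed hyperbolic manifold of dimension $2n\ge4$ has no K\"ahler metric \cite{CT}, and the metric of $\mathbf H^{2n}$ is not even almost K\"ahler \cite{OS}. It is a long-standing problem whether there is a similar incompatibility with symplectic geometry. LeBrun \cite{LeBrun} made a conjecture implying that closed hyperbolic $4$--manifolds are never symplectic; see also \cite[Remark 1.13]{Kedra} and \cite{LM}. A symplectic form on a closed manifold lifts to a bounded, uniformly nondegenerate form on the universal cover, so the problem has a large-scale version: does $\mathbf H^{2n}$ carry such a form? Here we answer this question affirmatively, in all even dimensions and for variable curvature.

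A metric has \emph{bounded geometry} if its injectivity radius is bounded below and each covariant derivative of its curvature, of order zero or more, is bounded. We call a tensor \emph{bounded} if it and each of its covariant derivatives are bounded. Let $\lambda_{\st}$ be the radial primitive of the standard symplectic form $\omega_{\st}$ on $\R^{2n}$.

\begin{thm}\label{thm:symplectic}
Let $W$ be a complete simply connected Riemannian manifold of dimension $2n\ge4$, with bounded geometry and sectional curvature at most $-1$. There is a diffeomorphism $F\colon W\to\R^{2n}$ such that $\lambda=F^*\lambda_{\st}$ is bounded and $\inf_W|(d\lambda)^n|>0$.
\end{thm}

\begin{cor}\label{cor:almost-kahler}
Every Hadamard manifold of dimension $2n\ge 4$ with curvature between two negative constants is bi-Lipschitz diffeomorphic to $\R^{2n}$ with a metric $\omega_{\st}(\cdot,J\cdot)$ of bounded geometry, where $J$ is a compatible almost complex structure.
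\end{cor}

Thus the bi-Lipschitz type of the universal cover never prevents a closed negatively curved manifold of even dimension from being symplectic. Our forms are not equivariant, and we make no claim about closed quotients.

Most of the work is in the first part of the paper, which deals with contact forms. A $1$--form $\alpha$ on a Riemannian manifold of dimension $2m+1$ is \emph{$K$--uniform} if
\[
|\alpha|,\ |\nabla\alpha|,\ |\nabla^2\alpha|\le K
\qquad\text{and}\qquad
|\alpha\wedge d\alpha^m|\ge K^{-1}.
\]
When a metric is multiplied by a large constant, a fixed contact structure becomes nearly integrable on unit balls, and uniformity is lost. We show that an isotopy restores it.

\begin{thm}\label{thm:contact}
For each $m\ge1$ there is a constant $K(m)$ with the following property. Let $\alpha$ be a contact form on a closed Riemannian manifold $(M^{2m+1},g)$. For every sufficiently large $N$, there are a diffeomorphism $\phi$ isotopic to the identity and a function $v\ge\frac12\log N$ such that $e^v\phi^*\alpha$ is $K(m)$--uniform with respect to $N^2g$.
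\end{thm}

The second part of the paper iterates a version of this theorem for families. The iteration is possible because $K(m)$ does not depend on $\alpha$, and it produces a symplectic form because $v$ is positive everywhere.

\subsection{Methods}
If $g$ is compatible with $\alpha$, then $N\alpha$ is uniform, with universal constants, for the anisotropic metric $Ng+N^2\alpha^2$. This is because small balls look like balls in the Heisenberg group. To reach $N^2g$, we must stretch the contact directions by the large factor $\sqrt N$.

We do this one direction at a time. We choose parallel hypersurfaces, or walls, transverse to the given direction, make them convex in the sense of Giroux \cite{Giroux}, and insert a long collar along each. Making the walls convex worsens the constants, but the length of the collars does not affect them. A bounded number of steps therefore suffices, however large $N$ is. The one substantial result that we quote is the plug of Honda and Huang \cite{HH}, in the form given by Eliashberg and Pancholi \cite{EP}; see Theorem~\ref{thm:plug}.

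\subsection{Structure}
Section~\ref{sec:prelim} fixes notation. In Section~\ref{sec:walls} we make walls convex with uniform bounds. In Section~\ref{sec:scales} we insert the collars and prove Theorem~\ref{thm:contact}. Section~\ref{sec:hadamard} contains the proofs of Theorem~\ref{thm:symplectic} and Corollary~\ref{cor:almost-kahler}, followed by a discussion of related work.

\section{Preliminaries and notation}\label{sec:prelim}

\subsection{Families and bounds}\label{sec:families}
To keep track of uniformity, we treat many manifolds at once. Let $M$ be a disjoint union of arbitrarily many closed manifolds of dimension $2m+1$, grouped into \emph{levels} $M=M_1\sqcup M_2\sqcup\cdots$. The word ``bounded'' and the symbols $O(\cdot)$, $\lesssim$, $\approx$ refer to constants that work on all of $M$; they may depend on the order of a derivative. \emph{Levelwise} bounds may also depend on the level. The symbol $o(1)$ refers to uniform convergence on $M_j$ as $j\to\infty$. We freely discard finitely many levels.

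A \emph{parameter} is a positive function that is constant on each level. It is \emph{large} if it tends to infinity with $j$.

A frame is bounded if it and its dual coframe consist of bounded tensors. An embedding is bounded if it and its inverse have bounded derivatives of each order in normal coordinates. An isotopy is bounded if it is generated by a bounded time-dependent vector field, time derivatives included. We often use the following test, which follows from the Koszul formula. Suppose that the structure functions and the Gram matrix of a frame are bounded, together with their iterated derivatives along the frame, and that the Gram matrix is uniformly positive. Then the curvature and the frame are bounded, and boundedness of any tensor can be checked by differentiating its components along the frame.

A contact form is \emph{uniform} if it is bounded and $|\alpha\wedge d\alpha^m|\gtrsim1$. We orient $M$ by $\alpha\wedge d\alpha^m$.

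Let $N$ be a large parameter. A collection of metrics and contact forms is \emph{$N$--tame} if the metrics have bounded geometry and are bounded with respect to each other, and the forms are uniform, except that each bound is allowed to be $N^{o(1)}$. Data with levelwise bounds are $N$--tame whenever $N$ grows fast enough. Indeed, it suffices that $\log N$ exceed, on $M_j$, both $j$ and all the bounds of order at most $j$.

Given a large parameter $\Lambda$ and a frame, a function is \emph{$p$--slow} if, for each $k\ge1$, its $k$--fold derivatives along the frame are $O(\Lambda^{-pk})$.

\subsection{Contact forms and isotopies}\label{sec:gray}
We write $\alpha'\succeq\alpha$ if $\alpha'=e^v\phi_1^*\alpha$, where $(\phi_s)_{s\in[0,1]}$ is a levelwise bounded isotopy, $v$ is levelwise bounded, and $v\ge-C$ for a single constant $C$. This relation is transitive.

\begin{lemma}\label{lem:gray}
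Let $\alpha_s=\alpha_0+s\dot\alpha$, $s\in[0,1]$, be levelwise uniform contact forms, with bounds independent of $s$. If $\dot\alpha\wedge d\alpha_s^m\ge-C\,\alpha_s\wedge d\alpha_s^m$, then $\alpha_1\succeq\alpha_0$, with $v\ge-C$.
\end{lemma}
\begin{proof}
Gray's argument gives a levelwise bounded isotopy $\chi_s$ such that $\chi_s^*\alpha_s=e^{u_s}\alpha_0$ and $\partial_su_s=\dot\alpha(R_s)\circ\chi_s$, where $R_s$ is the Reeb field of $\alpha_s$. Since $\dot\alpha\wedge d\alpha_s^m=\dot\alpha(R_s)\,\alpha_s\wedge d\alpha_s^m$, we have $u_1\ge-C$.
\end{proof}

The lemma applies to any bounded $C^1$--small perturbation of a uniform form. For example, let $\alpha$ be $K$--uniform. Mollifying in normal coordinates, at a small scale depending on $K$, gives a $C^1$--close form $\alpha^\sharp$ to which the lemma applies with $C=1$. The form $\alpha^\sharp$ is uniform, and its bounds of \emph{all} orders depend only on $K$ and the bounds on the metric.

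\subsection{Characteristic foliations and plugs}
Let $\Sigma\subset M$ be a hypersurface with a volume form $\mu$, and let $\beta=\alpha|_\Sigma$. Define the \emph{characteristic field} $X$, a function $\kappa$, and an operator $\cL$ by
\[
\iota_X\mu=\beta\wedge d\beta^{m-1},\qquad
\kappa\mu=d\beta^m,\qquad
\cL f=\kappa f-mXf.
\]
Then
\begin{equation}\label{eq:L}
(\cL f)\mu=f\,d\beta^m+m\,\beta\wedge df\wedge d\beta^{m-1}.
\end{equation}
A closed hypersurface is convex exactly when $\cL f>0$ for some $f$. Replacing $(\alpha,f)$ by $(e^v\alpha,e^vf)$ has the effect
\begin{equation}\label{eq:conformal}
\kappa\mapsto e^{mv}(\kappa+mXv),\qquad \cL f\mapsto e^{(m+1)v}\cL f.
\end{equation}

The zeros of $X$ are the zeros of $\beta$. At a zero, $d\beta$ is nondegenerate, and we call the zero \emph{positive} or \emph{negative} according to the sign of $\kappa$. Nearby, $X$ is $\kappa/m$ times the Liouville field of $\beta$. Hence the stable space of a positive hyperbolic zero and the unstable space of a negative one are isotropic for $d\beta$, and have dimension at most $m$. In a flow box of $X$, we have $\beta=e^u\beta_0$, where $\beta_0$ is a contact form on a cross-section.

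Let $(D,\alpha_D)$ be the standard contact ball of dimension $2m-1$. It embeds in standard contact $\R^{2m-1}$, and so, after a dilation, in any Darboux chart. For $b>0$, give $U_b=D\times[0,1]\times[-b,b]$ the contact form $\alpha_D+w\,dx$, where $x\in[0,1]$ and $w\in[-b,b]$. The characteristic foliation of $\Pi=\{w=0\}$ is spanned by $\partial_x$.

\begin{thm}[\cite{EP}, following \cite{HH}]\label{thm:plug}
For all $b,\sigma>0$, there is an isotopy $\phi_s$ supported in the interior of $U_b$ such that the characteristic foliation of $\phi_1^*(\alpha_D+w\,dx)$ on $\Pi$ is directed by a vector field that equals $\partial_x$ near $\partial\Pi$ and has the following properties.
\begin{enumerate}
\item It has a Lyapunov function, its zeros are hyperbolic, and their stable and unstable manifolds meet transversally.
\item An orbit entering at $(p,0)$ with $d(p,\partial D)>\sigma$ converges to a zero.
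\item Any orbit entering at $(p,0)$ converges to a zero or leaves at a point $(p',1)$ with $d(p,p')<\sigma$.
\end{enumerate}
\end{thm}

\section{Convex walls of bounded geometry}\label{sec:walls}

Let $h$ be a metric of bounded geometry on $M$ and let $\alpha$ be uniform. Let $y$ and $P\ge1$ be functions on an open set $\Omega\subset M$ such that $\nu=P\,dy$ is bounded and $|\nu|\gtrsim1$. The condition $\nu\wedge\mu=\vol_h$ defines a volume form on each level set of $y$, so $X$, $\kappa$, and $\cL$ are defined throughout $\Omega$. The sheets of $\Sigma=y^{-1}(\mathbb Z)$ are uniformly separated. Let $Z\subset\Sigma$ be a set at distance at least $100$ from $M\setminus\Omega$, and let $Z_s$ be its $s$--neighborhood in $\Sigma$. The goal of this section is the following proposition.

\begin{prop}\label{prop:walls}
After replacing $\alpha$ by a uniform form $\alpha'\succeq\alpha$, there are a bounded function $f$ and a constant $b_0>0$ such that
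\[
\cL f\gtrsim1\qquad\text{and}\qquad f\kappa\ge0
\]
on the $b_0$--neighborhood of $Z$ in $M$.
\end{prop}

A bounded $C^3$--small perturbation of $\beta=\alpha|_\Sigma$ extends to such a perturbation of $\alpha$, so by Lemma~\ref{lem:gray} we may perturb $\beta$ freely. We will twice need to make a generic property hold uniformly. For this we use a coloring argument in the manner of Donaldson \cite{Donaldson}.

By \emph{data} we mean the metric on $\Sigma$, the forms $\mu$ and $\beta$, and possibly a uniformly separated family of boundedly embedded compact balls or boxes. Let $O$ be the complement of this family. Bounded data with base points in $Z_{20}$ are precompact for smooth pointed convergence on balls of radius $10$. Let $\mathsf P_c$, $c>0$, be conditions on a point $p$ that involve only the data on $B(p,1)$ and become weaker as $c$ decreases.

\begin{lemma}\label{lem:generic}
Let $Z'\subset Z_{20}$ and $\eta_0>0$. Call a perturbation of $\beta$ \emph{allowed} if it is bounded, is supported in $O$, and has $C^3$ norm less than $\eta_0$. Suppose that the following hold for allowed perturbations of the data and for their pointed limits.
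\begin{enumerate}
\item For each $c$ there is an $\eta>0$ such that if $\mathsf P_c$ holds at a point, then $\mathsf P_{c/2}$ holds there after any change of the data of $C^3$ size $\eta$.
\item In any pointed limit $(\Sigma_\infty,p)$ with base points in $Z'$, there are arbitrarily $C^3$--small perturbations, compactly supported in $O\cap B(p,3)$, after which some $\mathsf P_c$ holds on $\overline B(p,2)$.
\end{enumerate}
Then, after an allowed perturbation, some $\mathsf P_c$ holds on all of $Z'$.
\end{lemma}
\begin{proof}
Divide a $1$--net of $Z'$ into finitely many $10$--separated classes, and treat the classes in turn. Suppose that, after an allowed perturbation, some $\mathsf P_c$ holds on the unit balls centered at the points of the earlier classes. By (1), there is an $\eta>0$ such that further perturbations of size $\eta$ preserve this, with $c/2$ in place of $c$, and keep the total size below $\eta_0$.

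For each pointed limit of the present data, choose a perturbation as in (2) of size less than $\eta/2$. By (1), it also works on $B(p,1)$ for all data close to this limit. By compactness, finitely many model perturbations serve all points of the present class. Their supports are far apart, and their sum is bounded. Adding this sum completes the inductive step.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:walls}]
\emph{Step 1: hyperbolic zeros.}
Let $\mathsf P_c$ say that either $|X(p)|\ge c$, or every eigenvalue of $\nabla X(p)$ has real part at least $c$ in absolute value. Condition (1) of Lemma~\ref{lem:generic} is clear.

For (2), first make $\beta$ transverse to the zero section on $\overline B(p,2)$. At a zero $o$, the linearization of the Liouville field is $\frac12 I+H$, where $H$ is a Hamiltonian matrix. Adding $t$ times the radial primitive of $d\beta(o)$, cut off near $o$, changes it to $\frac12I+(1+t)^{-1}H$. This is hyperbolic for all small $t\ne0$. So we may assume that $\mathsf P_c$ holds on $Z_{20}$.

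It follows that there is an $r\in(0,\frac1{100})$ such that the zeros in $Z_{15}$ are $10r$--separated and, for each such zero $o$, there is a bounded quadratic function $V_o$ on $B(o,4r)$ with
\begin{equation}\label{eq:lyapunov}
XV_o\gtrsim d(o,\cdot)^2.
\end{equation}
We call these the \emph{old zeros}. Let $\Sigma'$ be the set of points of $Z_{10}$ at distance at least $r$ from them. Then $|X|\gtrsim1$ on the $r/2$--neighborhood of $\Sigma'$.

\smallskip
\emph{Step 2: boxes.}
For a small $t_0>0$, choose bounded flow charts $C_i\times[0,3t_0]$ in which $X=\partial_t$, and subsets $C_i'\subset C_i$ at a definite distance from $\partial C_i$, such that the sets $C'_i\times[0,t_0]$ cover $\Sigma'$. We take the charts to meet $\Sigma'$, to have diameter less than $r/4$, and to fall into finitely many classes, each uniformly separated. A \emph{box} is the product of a boundedly embedded contact copy of $D$ in some $C_i$ with an interval of definite length in $[2t_0,3t_0]$. Fix a small closed ball $D'$ in the interior of $D$.

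We claim that there is a uniformly separated family of boxes such that each segment $\{p\}\times[2t_0,3t_0]$, $p\in C_i'$, enters some box through its copy of $D'$. We treat the classes in turn, always using boxes much smaller than these segments. Since the earlier boxes are small and uniformly separated, each segment contains a subsegment of definite length at a definite distance from all of them. Cover $C_i'$ by boundedly many copies of $D'$, so small that each of the corresponding copies of $D$ has such a free interval of times. Then choose short, mutually separated subintervals of these intervals. This proves the claim.

A nonsingular characteristic foliation, with its transverse contact structure, determines the germ of the ambient contact structure. This is proved by Moser's method, which preserves bounds. Hence, for some $b>0$, the boxes are the images of $\Pi$ under disjoint bounded contact embeddings of $U_b$, which meet $\Sigma$ only in the boxes.

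\smallskip
\emph{Step 3: plugs.}
Insert the plug of Theorem~\ref{thm:plug} in every box, with one small value of $\sigma$. This changes $\alpha$ by a bounded isotopy. Let $O$ be the complement of the boxes and of the balls $\overline B(o,r/4)$ around the old zeros; these sets are pairwise disjoint. We claim that if $\sigma$ is small, then the following holds, even after a $C^3$--small perturbation of $\beta$ supported in $O$, and also in pointed limits:
\begin{equation}\label{eq:short}
\parbox{0.8\textwidth}{\emph{Every orbit of $X$ that meets $Z_5$ has diameter at most $6r$ and converges in both directions to hyperbolic zeros.}}
\end{equation}

Let $X^0$ be the field obtained from the same perturbation without the plugs. It still satisfies \eqref{eq:lyapunov}. An orbit of $X$ follows $X^0$ outside the boxes. On entering a box, it is either trapped there, or it leaves within $O(\sigma)$ of the point where the orbit of $X^0$ would leave. Since $X^0$ needs a definite time to cross a box, only $O(1)$ such jumps occur in $X^0$--time $4t_0$.

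Call a point of $\Sigma'$ \emph{regular} if it is not interior to a box. Until it is trapped, an orbit starting at a regular point shadows the unperturbed orbit of Step 2 as closely as we wish. By Step 2 and Theorem~\ref{thm:plug}(2), it is therefore trapped within $X^0$--time $4t_0$, and it stays within distance $r$ of its starting point.

A piece of orbit in $Z_{10}$ without regular points lies in one box or in one ball $B(o,2r)$. In the second case, $V_o$ increases along it outside the boxes, and increases by a definite amount across each box, so it crosses finitely many boxes. An orbit consists of a piece without regular points, possibly followed by a piece starting at a regular point. Thus its diameter is at most $6r$, and it crosses finitely many boxes. Each of its ends either stays in one box, and converges by Theorem~\ref{thm:plug}(1), or stays outside the boxes, and converges to an old zero by \eqref{eq:lyapunov}. This proves \eqref{eq:short}.

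\smallskip
\emph{Step 4: removing connections.}
Let $\varphi_t$ be the flow of $X$, and let
\[
\rho_p(t)=\exp\Big(-\frac1m\int_0^t\kappa(\varphi_sp)\,ds\Big).
\]
Now let $\mathsf P_c$ say that $\rho_p(t)\ge2+c$ for some $|t|\le1/c$. This is a local condition by \eqref{eq:short}, and it satisfies condition (1) of Lemma~\ref{lem:generic}. The function $\rho_p$ is unbounded if the orbit of $p$ ends at a negative zero or starts at a positive zero. So, to verify condition (2), it suffices to remove all \emph{retrograde} orbits near $\overline B(p,2)$, meaning those that run from a negative zero to a positive one. Compactness of the ball then gives a single $c$.

A retrograde orbit lies in an unstable manifold and a stable manifold, both of dimension at most $m$ and both tangent to $X$. These cannot be transverse in $\Sigma^{2m}$. By Theorem~\ref{thm:plug}(1), the orbit is therefore not contained in a box, so it meets $O$. Take a small flow box in $O$ that it crosses once. There $\beta=e^u\beta_0$. Replace this by $e^u(\beta_0+\chi(t)H\,dt)$, where $t$ is the flow coordinate, $\chi$ is a bump function, and $H$ is a small function on the cross-section. The holonomy changes by the contact flow of $H$, which can move a given point in any direction. As in the Kupka--Smale theorem, the theorems of Sard and Baire now show that a generic perturbation supported in $O\cap B(p,3)$ makes the finitely many relevant pairs of manifolds transverse, hence disjoint, along $\overline B(p,2)$.

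By Lemma~\ref{lem:generic}, we may assume that $\mathsf P_c$ holds on $Z_2$.

\smallskip
\emph{Step 5: the function $f$.}
We average along orbits, as in the theory of quasi-Anosov systems \cite{Mane}. Let $p\in Z_1$ and $\theta=k/c$, where $k$ is an integer. For every $t$ there is a $t'$ with $|t'-t|\le1/c$ and $\rho_p(t')\ge2\rho_p(t)$. Hence the maximum of $\rho_p$ on $[-\theta,\theta]$ is at least $2^k$, and it is attained within $1/c$ of an endpoint. As $\kappa$ is bounded, we can fix $k$ so that $\rho_p(\theta)+\rho_p(-\theta)\ge3$ for all $p\in Z_1$. Let
\[
f(p)=\int_0^\theta\big(\rho_p(-s)-\rho_p(s)\big)\,ds.
\]
This is a bounded function, and
\[
\rho_p(t)f(\varphi_tp)=\int_0^\theta\big(\rho_p(t-s)-\rho_p(t+s)\big)\,ds.
\]
Differentiating at $t=0$ gives
\[
\cL f(p)=m\big(\rho_p(\theta)+\rho_p(-\theta)-2\big)\ge m.
\]
Extend $f$ from $Z_{1/2}$ to a bounded function on $M$. Then $\cL f\gtrsim1$ on a neighborhood of $Z$ in $M$ of definite size.

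\smallskip
\emph{Step 6: the sign of $f\kappa$.}
We make two bounded conformal changes as in \eqref{eq:conformal}, cut off inside this neighborhood. For $v=f\kappa/\cL f$,
\[
\kappa+mXv=f\Big(\frac{\kappa^2}{\cL f}+mX\Big(\frac{\kappa}{\cL f}\Big)\Big).
\]
So after the first change, $f\kappa\ge-Cf^2$. Next, for $v=-\frac12\log(f^2+\delta)$,
\[
f(\kappa+mXv)=\frac{f^2\cL f+\delta f\kappa}{f^2+\delta},
\]
which is nonnegative if the constant $\delta>0$ is small. Both changes preserve the inequality $\cL f\gtrsim1$.
\end{proof}

\section{Contact forms at small scales}\label{sec:scales}

In this section we prove the following two propositions. Their point is that the conclusions are uniform over all levels, although the hypotheses allow bounds that grow.

\begin{prop}\label{prop:rescale}
If $(g,\alpha)$ is $N$--tame, then there is a form $\alpha'\succeq N^{2/3}\alpha$ that is uniform for $N^2g$.
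\end{prop}

\begin{prop}\label{prop:enlarge}
Let $g\le g'$ be an $R$--tame pair of metrics. If $\alpha$ is uniform for $R^2g$, then there is a form $\alpha'\succeq\alpha$ that is uniform for $R^2g'$.
\end{prop}

Both rest on a lemma that stretches a single direction. Let $\Lambda$ be a large parameter, let $h$ have bounded geometry, and let $\alpha$ be uniform for $h$.

\begin{lemma}\label{lem:stretch}
Let $y$ be a function and let $(T,E_1,\dots,E_{2m})$ be a frame on an open set $\Omega$, with $Ty=1$ and $E_ay=0$. Let $P\ge1$ and $\ell\ge0$ be functions on $\Omega$, and extend $\ell$ by zero. Suppose that:
\begin{enumerate}
\item the structure functions of the frame, and their iterated derivatives along it, are bounded;
\item $P$ and $\ell$ are $10$--slow for this frame, and $P+\ell\lesssim\Lambda$;
\item $(T/P,E_1,\dots,E_{2m})$ is a bounded frame for $h$;
\item in the metric making $(T,E_1,\dots,E_{2m})$ orthonormal, the distance from $\supp\ell$ to $\partial\Omega$ tends to infinity with the level.
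\end{enumerate}
Then $h+\ell^2dy^2$ has bounded geometry, and some $\alpha'\succeq\alpha$ is uniform for it.
\end{lemma}

We prove Lemma~\ref{lem:stretch} at the end of the section. First we combine boundedly many such steps, building up a metric from squares of $1$--forms as in Nash's construction \cite{Nash}.

\begin{lemma}\label{lem:round}
Let $h^*$ be a metric, and let $\{\Omega_i\}$ be an open cover of $M$ that splits into finitely many classes of pairwise disjoint sets. Suppose that:
\begin{enumerate}
\item there are functions $0\le\psi_i\le1$ with $\max_i\psi_i=1$, and the $h$--distance from $\supp\psi_i$ to $M\setminus\Omega_i$ tends uniformly to infinity;
\item each $\Omega_i$ has an $h$--bounded coframe whose first $p$ members are exact forms $dy_{i1},\dots,dy_{ip}$;
\item there are constants $1\le\Lambda_{ik}\le\Lambda$ with $h^*\approx h+\sum_k\Lambda_{ik}^2dy_{ik}^2$ on $\Omega_i$;
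\item the functions $\psi_i$, the transition matrices between the coframes, and the coefficients of $h^*$ in the coframes are $20$--slow.
\end{enumerate}
Then $h^*$ has bounded geometry, and some $\alpha'\succeq\alpha$ is uniform for it.
\end{lemma}
\begin{proof}
We add the terms $\psi_i^2\Lambda_{ik}^2dy_{ik}^2$ to $h$, taking one class and one value of $k$ at each step. Fix a step and a set $\Omega_i$ in its class. Let $T_1,\dots,T_{2m+1}$ be the dual frame. By (3), the metric reached before this step is comparable on $\Omega_i$ to the metric making the fields $T_l/P_l$ orthonormal. Here $P_l=1$ for $l>p$, and
\[
P_l^2=1+\Lambda_{il}^2\sum_{i'}\psi_{i'}^2\qquad(l\le p),
\]
where $i'$ runs over the earlier classes and, if $l<k$, also takes the value $i$. The $P_l$ are $19$--slow and $O(\Lambda)$. By (4), the Gram matrix of the frame $(T_l/P_l)$ for the present metric has bounded derivatives.

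Every bracket $[T_l,T_{l'}]$ is annihilated by the closed forms $dy_{i1},\dots,dy_{ip}$. It is therefore a bounded combination of the fields $T_a$ with $a>p$, which are not rescaled. So the frame $(T_l/P_l)$ has bounded structure functions, and this remains true if $P_k$ is replaced by $1$. Lemma~\ref{lem:stretch} now applies, simultaneously on the sets of the class, with
\[
y=y_{ik},\quad T=T_k,\quad \{E_a\}=\{T_l/P_l:l\ne k\},\quad P=P_k,\quad \ell=\Lambda_{ik}\psi_i.
\]

After finitely many steps we reach a metric comparable to $h^*$. By (4), $h^*$ is a bounded tensor in the final frames, so the two metrics have the same bounded tensors.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:enlarge}]
Cover $M$ by $g$--balls $\Omega_i$ of radius $R^{-1/2}$, centered at a maximal $\frac14R^{-1/2}$--separated set, and take standard cutoffs $\psi_i$ supported in the balls of half the radius. A tame metric is nearly Euclidean at this scale, so the number of classes is bounded. On $\Omega_i$, take normal coordinates $x_k$ that diagonalize $g'$ at the center, with eigenvalues $\Lambda_{ik}^2\le R^{o(1)}$.

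Apply Lemma~\ref{lem:round} with $h=R^2g$, $h^*=R^2g'$, $p=2m+1$, $y_{ik}=Rx_k$, and $\Lambda=R^{1/100}$. The $k$--fold derivatives of the cutoffs are at most $R^{-k/2+o(1)}$, and those of the other functions in (4) are at most $R^{-k+o(1)}$. So all of them are $20$--slow.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rescale}]
Suppose first that $g$ is compatible with $\alpha$, that is, $g=\alpha^2+d\alpha(\cdot,J\cdot)$, where $J$ is a complex structure on $\ker\alpha$, extended by zero on the Reeb field. We will find $\alpha'\succeq N\alpha$. Let $\Lambda=N^{1/200}$ and
\[
h_e=\rho_e^2\,g+N^2\alpha^2,\qquad \rho_e=N^{1/2}\Lambda^e,\qquad e=0,1,\dots,100.
\]
Cover $M$ as above by $g$--balls of radius $N^{-1/4}$, with normal coordinates such that $dx_{2m+1}=\alpha$ at the center. For $h_e$, use the coframe
\[
(\rho_e\,dx_1,\ \dots,\ \rho_e\,dx_{2m},\ N\alpha).
\]
Since $\rho_e\le N$, it is orthonormal for a metric comparable to $h_e$. The dual fields $T_l$ have $g$--length $O(N^{-1/2})$. The only structure functions are $-N\,d\alpha(T_l,T_{l'})$, and these are bounded because $|d\alpha|_g$ is a dimensional constant. Along this frame, $k$--fold derivatives of the tame data are at most $N^{-k/2+o(1)}$, and those of the cutoffs are at most $N^{-k/4+o(1)}=\Lambda^{-50k+o(1)}$.

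In particular, the curvature of $h_0$ is bounded. To bound its injectivity radius, consider the map that sends $(s_1,\dots,s_{2m+1})$ to the point obtained from a given point by flowing along $T_{2m+1},\dots,T_1$ in turn, for times $s_{2m+1},\dots,s_1$. On a ball of definite size, this is a local diffeomorphism with bounded distortion. It is injective there, because the coordinates $x_1,\dots,x_{2m}$ determine $s_1,\dots,s_{2m}$, and $x_{2m+1}$ is monotone along $T_{2m+1}$. Thus $h_0$ has bounded geometry. The form $N\alpha$ is uniform for $h_0$, since it belongs to the coframe and $\vol_{h_0}\approx N^{m+1}\vol_g$.

The derivative estimates above show that Lemma~\ref{lem:round} applies to $h=h_e$ and $h^*=h_{e+1}$, with $p=2m$ and $\Lambda_{ik}=\Lambda$. After $100$ applications we obtain $\alpha'\succeq N\alpha$ that is uniform for $N^2(g+\alpha^2)$, and hence for $N^2g$.

For general $g$, the polar decomposition of $d\alpha|_{\ker\alpha}$ gives a compatible metric $g_c$ such that $(g,g_c,\alpha)$ is $N$--tame. Choose a parameter $1\le a\le N^{o(1)}$ with $g_c\le a^2g$. Apply the first case to $g_c$ with the parameter $R=N/a\ge N^{2/3}$, and then apply Proposition~\ref{prop:enlarge} to the pair $g_c\le a^2g$.
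\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:contact}]
Suppose that no constant works. Then for each $j$ there is a closed manifold $(M_j,g_j,\alpha_j)$ for which the conclusion with constant $j$ fails for arbitrarily large $N$. Choose such values $N_j$ so large that the union of the $M_j$ is $N$--tame. Proposition~\ref{prop:rescale} gives constants $K$ and $C$ and, for all large $j$, a $K$--uniform form $e^v\phi^*\alpha_j$ with $v\ge\frac23\log N_j-C$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stretch}]
By (1)--(3), the frame $(T/(P+\ell),E_a)$ passes the test of Section~\ref{sec:families} for $h+\ell^2dy^2$. Flowing a bounded chart of a level set of $y$ along $T/(P+\ell)$ gives a chart of definite size, which is injective because $y$ increases along the flow. So this metric has bounded geometry.

Let $Z$ be the set of points of $y^{-1}(\mathbb Z)$ within $h$--distance $1$ of $\supp\ell$. Apply Proposition~\ref{prop:walls}, and call the new form $\alpha$ again.

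\smallskip
\emph{The profile.}
Let $n$ be the integer nearest to $y$, and let $\tau=P\cdot(y-n)$. Let $0\le\chi\le1$ be an even cutoff function, equal to $1$ near $0$ and supported in a small interval $(-b_1,b_1)$, where $b_1<\frac12$. Let
\[
q=q(\tau,\ell)=\chi(\tau)\frac{\ell^2}{1+\ell^2\tau^2},\qquad Q=P(1+q).
\]
If the constant $b_1$ is small, then $q$ is a smooth function on $M$, supported in the $b_0$--neighborhood of $Z$. We have $q\lesssim\Lambda^2$ and
\begin{equation}\label{eq:symbol}
|\partial_\tau^k\partial_\ell^lq|\lesssim(1+q)^{1+k/2}.
\end{equation}
Indeed, where $\chi=1$ and $\ell\ge1$, this follows from $q=(\ell^{-2}+\tau^2)^{-1}$, and elsewhere all the derivatives are bounded.

Let $\mathcal F$ be the frame $(T/Q,E_1,\dots,E_{2m})$. We have
\[
\frac TQ\,\tau=\frac{1+(y-n)\,TP/P}{1+q},\qquad E_a\tau=(y-n)E_aP.
\]
By induction on the order, using \eqref{eq:symbol} and (2), every iterated derivative of $\tau$ along $\mathcal F$ is $O((1+q)^{-1})$, and every iterated derivative of $q$ is $O(1+q)$. If one of the fields is an $E_a$, then every term contains a derivative of $P$ or of $\ell$, and the bound for $q$ improves to $O(\Lambda^{-8}(1+q))$. It follows that $(1+q)^{-1}$ and $E_a\log Q$ have bounded derivatives along $\mathcal F$. Hence $\mathcal F$ has bounded structure functions, and $h$--bounded differential forms are bounded with respect to $\mathcal F$. Also, $E_a(Pq)=o(1)$.

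\smallskip
\emph{Inserting the collars.}
For $s\in[0,1]$, let
\[
\alpha_s=\alpha+s\,fqP\,dy.
\]
Since $dy\wedge dy=0$, the contact condition is linear in $s$. By \eqref{eq:L},
\[
\alpha_s\wedge d\alpha_s^m
=\alpha\wedge d\alpha^m+s\Big(q\,\cL f-\frac{mf}{P}X(Pq)\Big)\vol_h
\gtrsim(1+sq)\vol_h.
\]
Here we used that $X$ is a bounded combination of the $E_a$, so that $X(Pq)=o(1)$. Moreover,
\[
\dot\alpha\wedge d\alpha_s^m=q\,f\kappa\,\vol_h\ge0.
\]
Lemma~\ref{lem:gray} gives $\alpha_1\succeq\alpha$. The form $\alpha_1=\alpha+f\frac q{1+q}\,Q\,dy$ is bounded with respect to $\mathcal F$, and the volume form of $\mathcal F$ is comparable to $(1+q)\vol_h$. So $\alpha_1$ is uniform with respect to $\mathcal F$.

\smallskip
\emph{Spreading the collars out.}
Let
\[
G(\tau,\ell)=\int_0^\tau q(t,\ell)\,dt,\qquad
A=P+2G(b_1,\ell),\qquad
\tilde y=n+\frac{\tau+G(\tau,\ell)}{A}.
\]
Then $A\approx P+\ell$. By \eqref{eq:symbol}, $\partial_\ell^lG=O(\Lambda)$ for each $l$, so $A$ is $9$--slow and $(T/A,E_a)$ is a bounded frame for $h+\ell^2dy^2$. Where $y$ is near a half-integer $y_0$, we have $\tilde y=y_0+\frac PA(y-y_0)$, so $\tilde y$ is smooth. The function $\Delta=\tilde y-y$ satisfies $|\Delta|\le1$ and vanishes where $\ell=0$. Furthermore,
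\begin{equation}\label{eq:straighten}
A\,d\tilde y=Q\,dy+\big[(1+q)(y-n)\,dP+\partial_\ell G\,d\ell-(\tilde y-n)\,dA\big].
\end{equation}
By slowness, the term in brackets is $o(1)$, as are all of its derivatives along $\mathcal F$. In particular, $T\tilde y\approx Q/A>0$, and $\Delta$ has bounded derivatives along $\mathcal F$.

Let $\Phi_t$ be the flow of $T$, and let $\Xi_s(p)=\Phi_{s\Delta(p)}(p)$, extended by the identity. This is defined by (4). Since $1+sT\Delta>0$, each $\Xi_s$ is a local diffeomorphism homotopic to the identity, and thus a diffeomorphism. The isotopy $\Xi_s$ is levelwise bounded, and $y\circ\Xi_1=\tilde y$.

Let $(dy,e^1,\dots,e^{2m})$ be the coframe dual to $(T,E_a)$. Since $e^a(T)=0$, we can write $\Phi_t^*e^a=\sum_bc^a_b(\cdot,t)e^b$. By (1), for $|t|\le1$, the matrix $c$ and its inverse have bounded derivatives in $t$ and along $(T,E_a)$. We have
\[
\Xi_1^*e^a=\sum_bc^a_b(\cdot,\Delta)\,e^b,\qquad
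\Xi_1^*(A\,dy)=\frac{A\circ\Xi_1}{A}\,A\,d\tilde y.
\]
As $A$ is slow, $(A\circ\Xi_1)/A-1$ is $o(1)$ together with its derivatives. By \eqref{eq:straighten}, $\Xi_1$ pulls the coframe $(A\,dy,e^a)$ back to a coframe that is bounded with respect to $\mathcal F$. Therefore $\alpha'=(\Xi_1^{-1})^*\alpha_1$ is uniform for $h+\ell^2dy^2$, and $\alpha'\succeq\alpha$.
\end{proof}

\section{Symplectic forms on Hadamard manifolds}\label{sec:hadamard}

Let $W$ be as in Theorem~\ref{thm:symplectic}, and let $m=n-1$. In polar coordinates about a point, its metric is $dr^2+g_r$, where $g_r$ is a metric on the sphere $S=S^{2m+1}$.

\begin{lemma}\label{lem:spheres}
The form $dr$ is bounded on $\{r\ge\frac12\}$. Consequently, the metrics $g_r$, $r\ge1$, have uniformly bounded geometry. For each $L>0$, the metric $g_{r+L}$ is bounded with respect to $g_r$, and the metric of $W$ on $S\times[r,r+L]$ has the same bounded tensors as the product metric, uniformly in $r\ge1$. Moreover, $g_{r+L}\ge e^{2L}g_r$.
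\end{lemma}
\begin{proof}
By Hessian comparison, $1\le\nabla^2r\le C$ on the tangent spaces to the spheres, which gives the last assertion. Let $k\ge3$, and suppose that $\nabla^lr$ is bounded in norm for $1\le l<k$. Differentiating $|\nabla r|^2=1$ a total of $k-1$ times bounds the components of $\nabla^kr$ that have a radial argument. Differentiating once more and using $\nabla^2r\ge1$ shows that the tangential part $u$ of $\nabla^kr$ satisfies $\partial_r|u|\le-k|u|+C_k$. So $u$ is bounded too. The remaining assertions follow, since the radial flow is generated by a bounded vector field.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:symplectic}]
We first find a class of contact forms that can be carried from each sphere to a larger one. For each integer $j\ge K(m)$, we choose numbers $N_j$, $L_j$, and $R_j$, in this order.

If $R,r\ge1$ and $\alpha$ is $j$--uniform on $(S,R^2g_r)$, then the smoothing $\alpha^\sharp$ of Section~\ref{sec:gray} has bounds that depend only on $j$ and $W$. Choose $N_j$ growing so fast that all these data are $N$--tame, and let $L_j=\log N_j$. By Lemma~\ref{lem:spheres}, we can choose $R_j$ so that the pairs $N_j^2g_r\le g_{r+L_j}$ are $R$--tame. We also take $R_j$ large enough that Theorem~\ref{thm:contact} applies, with $N=R_j$, to the standard contact form $\alpha_{\st}$ on $(S,g_1)$.

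Let $M_j$ be the disjoint union of the manifolds $(S,R_j^2g_r,\alpha^\sharp)$, over all $r\ge1$ and all $j$--uniform forms $\alpha$. Apply Proposition~\ref{prop:rescale} and then Proposition~\ref{prop:enlarge}. We obtain constants $K$ and $C$ such that, for all large $j$, each component of $M_j$ has a form
\[
e^v\phi_1^*\alpha^\sharp,\qquad v\ge\tfrac23\log N_j-C,
\]
that is $K$--uniform for $R_j^2g_{r+L_j}$. The isotopies and the functions $v$ are bounded on $M_j$.

Fix $j\ge K$ so large that $v\ge2$ on $M_j$. Let $L=L_j$ and $r_k=1+kL$. The forms just obtained are again $j$--uniform, so we can smooth them and repeat; each smoothing lowers $v$ by at most $1$. Starting from the form given by Theorem~\ref{thm:contact}, we get contact forms $\alpha_k$ on $(S,g_{r_k})$ such that $\ker\alpha_0$ is isotopic to $\ker\alpha_{\st}$ and
\begin{equation}\label{eq:step}
\alpha_{k+1}=\phi_{k,1}^*(e^{w_k}\alpha_k),\qquad w_k\ge1.
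\end{equation}
The forms $\alpha_k$ are uniform, and the isotopies $\phi_{k,s}$ and the functions $w_k$ are bounded, with constants independent of $k$.

Let $\zeta\colon[0,1]\to[0,1]$ be smooth and nondecreasing, equal to $0$ near $0$ and to $1$ near $1$. On the shell $S\times[r_k,r_{k+1}]$, let $s=(r-r_k)/L$, and define a map to the symplectization $(S\times\R,e^t\alpha_k)$ by
\[
\Psi_k(x,r)=\big(x',\ s+\zeta(s)(w_k(x')-1)\big),\qquad x'=\phi_{k,\zeta(s)}(x).
\]
For fixed $x'$, the second component has $s$--derivative at least $1$. So $\Psi_k$ is a bounded embedding with values in a region $0\le t\le C'$. By Lemma~\ref{lem:spheres}, the form $\lambda=\Psi_k^*(e^t\alpha_k)$ is bounded and $|(d\lambda)^n|\gtrsim1$, uniformly in $k$.

Near $r=r_k$, we have $\lambda=e^{(r-r_k)/L}\alpha_k$. Near $r=r_{k+1}$, equation \eqref{eq:step} gives $\lambda=e^{(r-r_{k+1})/L}\alpha_{k+1}$. Hence $\lambda$ is smooth on $\{r\ge1\}$.

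Equation \eqref{eq:step} and the choice of $\alpha_0$ identify all these symplectizations with $(\R^{2n}\setminus\{0\},\lambda_{\st})$. The hypersurfaces $\{t=0\}$ become nested star-shaped spheres, which go to infinity because $w_k\ge1$, and $\Psi_k$ maps the $k$th shell onto the region between two consecutive ones. So the $\Psi_k$ combine into a diffeomorphism $F$ from $\{r\ge1\}$ to the complement of an open star-shaped domain, with $F^*\lambda_{\st}=\lambda$. Near $r=1$, the map $F$ sends rays to rays, by a diffeomorphism of $S$ that is isotopic to the identity. It therefore extends to a diffeomorphism $W\to\R^{2n}$. The required bounds hold on the unit ball by compactness.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:almost-kahler}]
Running the Ricci flow for a short time replaces the metric by a bi-Lipschitz one with bounded curvature derivatives, and the curvature remains negatively pinched \cite{Kapovitch}. After rescaling, Theorem~\ref{thm:symplectic} applies. Let $J$ be the orthogonal factor in the polar decomposition of $d\lambda$. Then $d\lambda(\cdot,J\cdot)$ is a bounded, uniformly positive symmetric tensor. It is therefore a metric of bounded geometry that is bi-Lipschitz to the given one.
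\end{proof}

\subsection{Comparison with previous works}
Gromov's h-principle \cite{Gromov} gives symplectic forms on all open almost complex manifolds, but with no uniform control. Such control is a real restriction; see \cite{GT,Groman} for obstructions, and \cite{GT} for its role in the theory of symplectic foliations. McDuff \cite{McDuff} proved that K\"ahler Hadamard manifolds are symplectomorphic to $\R^{2n}$. There the metric is compatible with a given form, whereas in Theorem~\ref{thm:symplectic} only the metric is given.

Two earlier constructions bring hyperbolic and symplectic geometry together by changing the manifold. Fine and Panov \cite{FP} showed that every closed oriented even-dimensional manifold receives a map of positive degree from a symplectic manifold of the same dimension. Lin and Martelli \cite{LM} constructed closed symplectic $4$--manifolds that underlie hyperbolic orbifolds. Neither result gives a form on $\mathbf H^{2n}$ itself, since pulling back along a branched covering creates degeneracies.

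On the contact side, Honda and Huang \cite{HH} proved that a closed hypersurface can be made convex by a $C^0$--small isotopy; the three-dimensional case is due to Giroux \cite{Giroux}. Steps 2 and 3 in the proof of Proposition~\ref{prop:walls} adapt the blocking argument of \cite{HH,EP}. What that proposition adds is a bound that does not depend on the size of the hypersurface. Uniform contact forms on large flat tori can be obtained as covers of the contact tori of Bourgeois \cite{Bourgeois}. Passing to a cover changes the contact structure, already on $T^3$, while Theorem~\ref{thm:contact} keeps its isotopy class. Finally, Etnyre, Komendarczyk, and Massot \cite{EKM} showed that a contact $3$--manifold with a sufficiently pinched, positively curved compatible metric is tight. Theorem~\ref{thm:contact} and polar decomposition show that, in contrast, every contact structure on $S^3$ has a compatible metric that is bi-Lipschitz to a round one with a universal constant.

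\end{document}
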